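\documentclass[12pt]{amsart}
\usepackage[a4paper, left=28mm, right=28mm, top=28mm, bottom=34mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\def\P{\mathbb{P}}
\def\A{\mathbb{A}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\Gm{\mathbb{G}_m}
\def\O{\mathcal{O}}
\def\T{\mathcal{T}}
\def\cN{\mathcal{N}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cG{\mathcal{G}}
\def\cF{\mathcal{F}}
\def\fl{\mathfrak{l}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\add}{add}
\numberwithin{equation}{section}

\begin{document}
\title[Class groups of Artin-Schreier coverings]{Cohen-Lenstra moments for Artin-Schreier coverings of the projective line in odd characteristic}
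\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the divisor class groups of Artin-Schreier curves over a finite field of odd characteristic $p$. For every odd prime $\ell\neq p$, we prove that each moment of the $\ell$-part converges to its Cohen-Lenstra-Martinet value as the genus grows, provided that the field is large enough in terms of the moment. Results of this kind were known for tamely ramified coverings, by the work of Ellenberg-Venkatesh-Westerland and Landesman-Levy.
\end{abstract}
\maketitle

\section{Introduction}
Let $q$ be a power of an odd prime $p$. A smooth projective geometrically connected curve $X$ over $\F_q$, together with a $\Z/p\Z$-covering $X\to\P^1$, is called an \textit{Artin-Schreier curve}. If the conductor has degree $n$, the genus is $(p-1)(n-2)/2$. Let $\mathrm{AS}_n(q)$ be the set of isomorphism classes of such coverings with conductor of degree $n$ in which $\infty$ splits completely. Each of them is a curve $X_f$ with an equation
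\begin{equation}\label{AS}
y^p-y=f(x),
\end{equation}
where $f\in\F_q(x)$ vanishes at $\infty$ and the orders of its poles are prime to $p$.

We fix an odd prime $\ell\neq p$ and put $\O:=\Z_\ell[\zeta]/(1+\zeta+\dots+\zeta^{p-1})$. The $\ell$-part $\Cl_\ell(X)$ of $\mathrm{Pic}^0(X)(\F_q)$ is a finite $\O$-module. The heuristics of Cohen-Lenstra \cite{CL}, Cohen-Martinet \cite{CM} and Friedman-Washington \cite{FW} lead one to expect that, for $q\not\equiv1 \bmod \ell$, each module occurs with frequency inversely proportional to its number of automorphisms. The corresponding prediction for the \textit{$N$-moment}, the average number of surjections onto a finite $\O$-module $N$, is $1$. When $\F_q$ contains $\ell$-th roots of unity, the Weil pairing changes this value to
$$w_q(N):=\sharp\{\,\omega\in\textstyle\bigwedge^2_{\Z}N\mid \zeta\omega=\omega,\ q\omega=\omega\,\},$$
where $\zeta$ acts diagonally. We prove that these are the correct moments.

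\begin{thm}\label{main}
Let $N$ be a finite $\O$-module. There exist constants $M,\delta>0$, depending only on $p$ and $N$, such that
$$\Bigg\lvert\frac{1}{\sharp \mathrm{AS}_n(q)}\sum_{X\in \mathrm{AS}_n(q)}\sharp\Sur_\O(\Cl_\ell(X),N)-w_q(N)\Bigg\rvert\leq M^nq^{1-\delta n}$$
for every power $q$ of $p$ and every $n\geq2$. In particular, for every fixed $q>M^{1/\delta}$, the $N$-moment converges to $w_q(N)$ as $n\to\infty$. For even $n$, the same holds in the subfamily of ordinary curves, that is, of those $X_f$ for which all the poles of $f$ are simple.
\end{thm}

If all the moments of a sequence of random finite $\O$-modules tend to $1$, their distributions tend to the Cohen-Lenstra distribution \cite{SW}. Hence we obtain the following.

\begin{cor}
Let $q$ and $n$ tend to infinity in any manner, with $q\not\equiv1\bmod\ell$. Then the proportion of $X\in \mathrm{AS}_n(q)$ with $\Cl_\ell(X)\cong N$ tends to
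$$\frac1{\sharp\Aut_\O(N)}\prod_{\fl}\prod_{i\geq1}\bigl(1-\sharp(\O/\fl)^{-i}\bigr),$$
where $\fl$ runs over the maximal ideals of $\O$.
\end{cor}

For hyperelliptic curves in odd characteristic, Ellenberg, Venkatesh and Westerland computed the moments up to an error $O(q^{-1/2})$ \cite{EVW}. Kim extended their work to Kummer coverings \cite{Kim}. Landesman and Levy found the exact moments for large fixed $q$, first for hyperelliptic curves \cite{LL1} and then for every Galois group of order prime to $q$ \cite{LL2}. These proofs compute the homology of complex Hurwitz spaces and transfer it to characteristic $p$ by tameness, which is not available for \eqref{AS}. For Artin-Schreier curves, the statistics of zeta functions and some low moments of $L$-functions were studied in \cite{BDFL}, \cite{FJL}. We know of no earlier result on the moments of $\Cl_\ell(X)$ for fixed odd $q$.

As in \cite{LL1} and \cite{LL2}, the lower bound for $q$ depends on $N$. Thus we do not obtain the whole distribution for a single $q$.

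We follow \cite{EVW} in deducing the point count from homological stability, and \cite{RW}, \cite{LL2} in proving stability by bounding the cone of a stabilization map. However, we prove stability and compute the stable homology directly in characteristic $p$. The gluing of branched discs is replaced by a rigid analytic gluing, which is possible when the polar parts of $f$ are small compared with the distances between the poles. It produces factorizable sheaves on symmetric powers of the line; compare \cite{Ho}, \cite{KS}. The connectivity of the arc complex is replaced by Artin's vanishing theorem, and the stable homology is found by a finite Fourier transform. Characteristic zero is used only for a crude bound on Betti numbers.

Section 2 introduces the parameter spaces and states the cohomological form of the theorem. Section 3 describes the gluing. Sections 4 to 8 contain the proof of Theorem \ref{main}.

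\section{Basic properties of the parameter spaces}
We work over $k:=\overline\F_p$ and trivialize Tate twists. Unless other coefficients are shown, sheaves and cohomology have coefficients in $\Lambda:=\overline{\mathbb Q}_\ell$, and $H_i$ is the dual of $H^i$. We assume $N\neq0$ and fix a power $e$ of $\ell$ with $eN=0$.

A \textit{type} is a finitely supported sequence $r=(r_c)$ of non-negative integers, indexed by the positive integers $c$ prime to $p$. We denote by $1_c$ the type whose only non-zero entry is $r_c=1$. We put
$$\lvert r\rvert:=\sum r_c,\qquad d(r):=\sum cr_c,\qquad n(r):=\lvert r\rvert+d(r).$$
Let $Z_r\cong\A^{\lvert r\rvert}$ be the space of tuples $(B_c)$ of monic polynomials with $\deg B_c=r_c$, and put $B:=\prod B_c^c$. Let $P_r\cong\A^{n(r)}$ be the space of pairs $((B_c),C)$, where $C$ is a polynomial of degree $<d(r)$. We write $f=C/B$ for such a pair and identify $Z_r$ with $\{C=0\}\subset P_r$. Let $U_r\subset P_r$ be the affine open subset where $\prod B_c$ is separable and $C$ is prime to $B$. It parametrizes the functions with $f(\infty)=0$ having exactly $r_c$ poles of order $c$ for each $c$.

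Let $r\neq0$, and let $f\in U_r(k')$ be a geometric point. Twisting $N$ by $X_f\to\P^1$ gives a locally constant sheaf $\cN_f$ outside the poles. We trivialize it near $\infty$ by the solution of \eqref{AS} with $y(\infty)=0$. A \textit{framed torsor} is a pair $(\T,\tau)$, where $\T$ is an $\cN_f$-torsor on $\A^1\setminus\{\text{poles}\}$ and $\tau$ is a section of $\T$ over $k'((x^{-1/e}))$. It has no non-trivial automorphisms. We denote by $\nu(\T)\in N$ its monodromy around $\infty$.

By the Grothendieck-Ogg-Shafarevich formula, framed torsors form a group $Y(f)$ of order $(\sharp N)^{n(r)}$. The group $N$ acts freely on it by translating $\tau$. Let $Y^0(f)$ be the kernel of $\nu$. Since $\zeta-1$ is a unit of $\O$, we have
$$V(f):=Y^0(f)/N=H^1(\P^1\setminus\{\text{poles}\},\cN_f)=\Hom_\O(T_f,N),$$
where the Tate module $T_f$ of $X_f$ is free over $\O$ of rank $n(r)-2$. In particular, $\nu$ is surjective. The curves $X_f$ form a smooth family, and these groups are the fibers of finite \'etale group schemes $Y_r$, $Y_r^0$, $V_r$ over $U_r$. We let $Y_0$ be a point.

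For $v\in V(f)$, let $\omega(v)\in\bigwedge^2N$ be the image of the element of $\bigwedge^2T_f$ given by the Weil pairing. It is fixed by $\zeta$, and it is determined by the cup products $v\cup v$ with respect to the $\zeta$-invariant pairings $N\times N\to\Z/e\Z$. For $\omega\in(\bigwedge^2N)^\zeta$, let $V_{r,\omega}\subset V_r$ be the open and closed subscheme of \textit{surjective} homomorphisms $v$ with $\omega(v)=\omega$.

\begin{thm}\label{coh}
There exists a constant $\alpha$, depending only on $p$ and $N$, such that $H^i(U_r)\to H^i(V_{r,\omega})$ is an isomorphism for every $\omega\in(\bigwedge^2N)^\zeta$ whenever $r_c\geq\alpha(i+1)$ for some $c<p$.
\end{thm}

Translations of $x$ act on $P_r$ and $Y_r$. So does $\Gm$, by the substitution $x^{1/e}\mapsto t^{-1}x^{1/e}$, and it acts on $P_r$ with positive weights. A generator of $\mu_e\subset\Gm$ fixes $f$ and $\T$, and adds $\nu(\T)$ to $\tau$. We shall use the following standard facts.

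\begin{lem}\label{standard}\
\begin{enumerate}
\item The cohomology of a $\Gm$-equivariant complex on $P_r$ or $Z_r$ is its stalk at the origin.
\item If $r\neq0$ and $\cF$ is a translation-equivariant sheaf on $Z_r$, then $H^a_c(Z_r,\cF)=0$ for $a\leq1$.
\item Let $\pr\colon X\to S$ be smooth, and let $X'\subset X$ be open and dense in each fiber. For sheaves $\cG$ on $X$ and $\cF$ on $S$, every morphism $\cG\to\pr^*\cF$ on $X'$ extends uniquely to $X$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) is the contraction lemma. For (2), we may pull back to the space $\A^{\lvert r\rvert}=\A^1\times\A^{\lvert r\rvert-1}$ of ordered roots, where $\cF$ comes from the second factor. For (3), the Milnor fibers of $\pr$ remain non-empty and connected after intersecting with $X'$. Hence $\pr^*\cF=j_*j^*\pr^*\cF$ for the inclusion $j$ of $X'$.
\end{proof}

Let $K$ be the completion of an algebraic closure of $k((t))$. For a closed subset $Z$ of a $k$-variety $P$, the \textit{tube} of $Z$ is the set of points of the Berkovich space $P_K^{\mathrm{an}}$ whose reduction is defined and lies in $Z$.

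\begin{lem}\label{algebraize}
Let $P$ be smooth, $U\subset P$ dense and open, and $Y\to U$ finite \'etale. Every analytic section of $Y$ over the intersection of $U_K^{\mathrm{an}}$ with the tube of $Z$ comes from a section over $P'\times_PU$, for some \'etale neighborhood $P'$ of $Z$ in $P$. This section is unique up to shrinking $P'$.
\end{lem}
\begin{proof}
Let $\overline Y$ be the normalization of $P$ in $Y$. Power-bounded functions on the generic fiber of a flat normal formal scheme are formal functions \cite[Theorem 7.4.1]{dJ}. Hence the tube of a connected closed subset of $\overline Y$ is connected. Being normal, it stays connected when we remove $\overline Y\setminus Y$. The image of the section therefore corresponds to a union $Z'$ of connected components of the preimage of $Z$. Over each closed point of $Z$ there is exactly one point of $Z'$, and the local degree of $\overline Y\to P$ there is $1$. So a neighborhood of $Z'$ in $\overline Y$ is the required $P'$.
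\end{proof}

\section{Some facts about gluing of framed torsors}\label{gluing}
Where $\lvert f\rvert<1$, the equation \eqref{AS} has the canonical solution $y=-\sum_{i\geq0}f^{p^i}$. Hence a small summand of $f$ can be discarded. This is used in \cite[Section 4]{Mik} to compute reductions of Artin-Schreier curves one polar part at a time. In this section, we use it to glue torsors.

Let $r=r^1+\dots+r^s$ be a sum of types, and write $f_j=C^j/B^j$ for a point of $P_{r^j}$, where $j$ is an index. Let $W$ be the scheme of tuples $(f_1,\dots,f_s,\rho)$, where the $B^j$ are pairwise coprime and $\rho=(\rho_{ij})_{i\neq j}$ consists of $e$-th roots of $x'-x$ modulo $(B^i(x),B^j(x'))$. The scheme $W$ is \'etale over $\prod P_{r^j}$, and also over $P_r$ by $f=\sum f_j$. The preimages of $\prod U_{r^j}$ and $U_r$ coincide. Let $W_0\subset W$ be the locus where all the $C^j$ vanish. We call a point of $W_0$ \textit{diagonal} if each $B^j$ is a power of a linear polynomial.

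\begin{prop}\label{glue}
After replacing $W$ by an \'etale neighborhood of $W_0$, there is an isomorphism of group schemes
$$\mu\colon Y_{r^1}\times\dots\times Y_{r^s}\to Y_r,\qquad (\T_j,\tau_j)_j\mapsto(\T,\tau),$$
over the preimage of $U_r$ in $W$. It is functorial in $N$ and satisfies the following.
\begin{enumerate}
\item It is symmetric and associative, and $\nu(\T)=\sum\nu(\T_j)$. Adding $h\in N$ to all the $\tau_j$ adds $h$ to $\tau$.
\item Near a diagonal point, changing $\rho$ has the same effect as translating each $\tau_j$ by an integral combination of the $\nu(\T_i)$.
\item If $s=2$, $r^2=1_c$ and $\nu(\T_2)=0$, then, near any point of $W_0$, changing $\rho$ has the same effect as translating $\tau_2$ by an element depending only on $\T_1$.
\item Near a diagonal point, cup products of torsors with $\nu=0$ are additive under $\mu$. This holds for any $\zeta$-invariant pairing of two $\O/e\O$-modules with values in $\Z/e\Z$.
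\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{algebraize}, it suffices to work on the tube of $W_0$. We first define $\mu$ at a geometric point of the tube. Let $O_j\subset\A^{1,\mathrm{an}}$ be the union of the open discs of radius $1$ around the poles of $f_j$. These sets are disjoint, and $\lvert f_j\rvert<1$ outside $O_j$. Together with $\Omega:=\{\,\lvert f_j\rvert<1\text{ for all }j\,\}$, they cover $\A^{1,\mathrm{an}}$. On $\Omega$, all the sheaves $\cN_f$, $\cN_{f_j}$ are canonically equal to $N$. On $O_j$, we have $\cN_f=\cN_{f_j}$ and $\cN_{f_i}=N$ for $i\neq j$.

Let $\Kum(x-a)$ be the torsor of $e$-th roots of $x-a$, framed by $x^{1/e}(1-a/x)^{1/e}$. On the connected set $\A^{1,\mathrm{an}}\setminus O_i$, Kummer theory gives an isomorphism of framed torsors
\begin{equation}\label{kummer}
\T_i\cong\sum_a n_a\Kum(x-a)\qquad(n_a\in N),
\end{equation}
where $a$ runs over the poles of $f_i$. The root $\rho_{ij}$ selects a branch of each $(x-a)^{1/e}$ on $O_j$, and hence a section $t_{ij}$ of $\T_i$ on $O_j$. This section does not depend on the choice of the $n_a$. Indeed, only their sum over each disc is determined, but for $a,a'$ in the same disc, the ratio of the selected branches is the root of $(x-a)/(x-a')$ congruent to $1$, which equals $1$ at $\infty$.

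We define $\T$ to be $\sum_i\T_i$ on $\Omega$ and $\T_j$ on $O_j$, glued by means of $t_j:=\sum_{i\neq j}t_{ij}$. We put $\tau:=\sum\tau_j$. The torsor $\T$ is algebraic by the comparison theorem for coefficients of order prime to $p$ \cite[Section 7.5]{Ber}.

This construction is locally constant on the base. To see this, pass to an \'etale neighborhood of the given point on which the poles and the $\T_j$ are defined. The isomorphisms \eqref{kummer} and the inequalities $\lvert f_j\rvert<1$ hold already outside discs of some radius $\theta<1$. They then hold over a neighborhood of the point, because sections of finite \'etale coverings extend from compact subsets to neighborhoods. Hence we can glue in the family, with discs of a fixed radius between $\theta$ and $1$. At each nearby point, this gives the torsor defined above.

The map $\mu$ is a homomorphism between groups of the same order. Suppose that $\tau$ extends to a section of $\T$. Then $\T_j$ is trivial on $O_j$, so we can take $n_a=0$ in \eqref{kummer}, and $\tau_j$ extends to the complement of $O_j$. This extension agrees with the given section on $O_j$ near the boundary, so $(\T_j,\tau_j)$ is trivial. Hence $\mu$ is bijective.

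The expressions \eqref{kummer} add under $\mu$, which gives associativity and the formula for $\nu$. Adding $h$ to $\tau_j$ adds $h$ to $\tau$ and to $t_i$ for $i\neq j$. After translating by $-h$ on $\Omega$, we see that
\begin{equation}\label{shift}
\text{adding $h$ to $\tau_j$ has the same effect as subtracting $h$ from $t_j$.}
\end{equation}
This completes (1). Changing $\rho$ changes $t_{ij}$ by a constant on each disc, and the constant is a multiple of $\nu(\T_i)$ if $O_i$ is a single disc. So \eqref{shift} gives (2) and (3).

In (4), the framing $\tau_j$ extends to the complement of a compact subset of the disc $O_j$. Thus $\T_j$ comes from a class in $H_c^1(O_j,\cN_{f_j})$, where the sheaf is extended by zero at the poles. The class of $\T$ is the sum of the images of these classes. Their supports are disjoint, and (4) follows.
\end{proof}

Let $\mathcal A_r$ be the restriction to $Z_r$ of the derived direct image of $\Lambda$ under $Y_r\to P_r$. Let $\cH_r^b$ be its $b$-th cohomology sheaf, and put $\cH_r:=\bigoplus_b\cH^b_r$. By Lemma \ref{standard} (1), we have
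$$H^b(Y_r)=(\cH_r^b)_0=H^0(Z_r,\cH_r^b).$$
By Proposition \ref{glue} and the K\"unneth formula, we have
\begin{equation}\label{factor}
\cH_r\cong\cH_{r^1}\boxtimes\dots\boxtimes\cH_{r^s}\quad\text{on }W_0.
\end{equation}

Evaluating global sections at a diagonal point and dualizing, we get a product $\bigotimes H_*(Y_{r^j})\to H_*(Y_r)$. On classes with $\nu=0$, it is independent of $\rho$ by Proposition \ref{glue} (2). It is then independent of the point, since configuration spaces of $\A^1$ are connected. Hence $\bigoplus_rH_*(Y_r^0)$ is an associative graded-commutative algebra, on which $N$ acts by automorphisms.

The invariant $\omega$ is additive under this product. The image in $N$ of the homomorphism attached to a product contains the images attached to the factors. Indeed, modulo that image, the product is a translate of the zero element, and hence so is each factor, by one and the same element.

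\section{Proof of Theorem \ref{main} (part 1)}\label{part1}
In Sections 4 to 7, we fix $c<p$. In this section, we shall determine the connected components when all the poles have order $c$.

\begin{prop}\label{connected}
If $r=j1_c$ and $j$ is sufficiently large, then $V_{r,\omega}$ is non-empty and connected for every $\omega\in(\bigwedge^2N)^\zeta$.
\end{prop}

We put $T:=T_f/eT_f$ and $m:=n(r)-2$. The Weil pairing corresponds to a unimodular hermitian form on $T$ for the involution $\zeta\mapsto\zeta^{-1}$. The monodromy group $\Gamma$ of $T$ over $U_r$ preserves this form. We use the following theorem \cite{Wag}, \cite{ZS}: for odd $\ell$ and $m\geq3$, a finite irreducible subgroup of $\mathrm{GL}_m(\overline\F_\ell)$ generated by transvections is conjugate to a special linear, symplectic or special unitary group over a finite subfield.

\begin{lem}\label{big}
If $j$ is sufficiently large, $\Gamma$ contains $\SU(T)$.
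\end{lem}
\begin{proof}
By varying $C$, we can prescribe the $2$-jets of $f$ at any two points. Hence the generic $f$ has $m$ simple critical points $x_1,\dots,x_m\in\A^1$, and the Galois group of $k(U_r)$ permutes them $2$-transitively.

The values $f(x_i)$ are linearly independent over $\F_p$. Indeed, differentiating a relation $\sum a_if(x_i)=0$ gives $\sum a_i\dot f(x_i)=0$ for every tangent vector $\dot f$ of $U_r$. These $\dot f$ are all the functions which vanish at $\infty$ and have poles of order $\leq c+1$ at the poles of $f$. They take arbitrary values at the $x_i$.

By stationary phase \cite[Section 7.9]{Katz90}, the wild inertia group at $t=\infty$ of the family $X_{tf}$ acts by the Artin-Schreier characters of $tf(x_1),\dots,tf(x_m)$. Hence $\Gamma$ contains the diagonal group $\langle\zeta\rangle^m$ for some basis of $T$, and its normalizer in $\Gamma$ permutes the coordinate lines $2$-transitively. We put $g_0:=\mathrm{diag}(\zeta,1,\dots,1)$.

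Next, write $r=r^1+r^2$ with non-zero types, and take $f=f_1+f_2$ in the tube of a diagonal point. Shrink $f_2$ by scaling $x$ around the center of its disc. The monodromy of this degeneration adds $\nu(\T_2)$ to $\tau_2$ and fixes $(\T_1,\tau_1)$. Applying this to the module $\O/e\O$, we obtain $1+X\in\Gamma$ such that $X^2=0$ and $X$ has rank one modulo each maximal ideal $\fl$.

We fix $\fl$ and put $F:=\O/\fl=\F_\ell(\zeta)$. By the above, $\Gamma$ acts irreducibly on $T\otimes_\O\overline F$. Let $G$ be the normal subgroup of its image generated by transvections. Then $T\otimes_\O\overline F$ is a direct sum of non-trivial irreducible $G$-modules. A transvection acts non-trivially on only one of them. Hence they are pairwise non-isomorphic, have dimension $\geq2$, and are permuted by $\Gamma$. Since $g_0-1$ has rank one, $g_0$ and its conjugates preserve each of them. So they are sums of coordinate lines, and $2$-transitivity shows that there is only one.

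Thus $G$ is a classical group. Its field of traces $F_0$ is contained in $F$, and $g_0$ normalizes $G$. The eigenvalues of $g_0$ show that $G$ is not symplectic and that $\zeta\in F_0$, so $F_0=F$. They also show that $G$ can be unitary only if the involution of $F_0$ inverts $\zeta$, that is, only if $\fl=\overline\fl$. Consequently, $G=\SU(T/\fl T)$ if $\fl=\overline\fl$, and $G=\SL(T/\fl T)$ otherwise.

The group $\SU(T/\ell T)$ is the product of these quasi-simple groups over the sets $\{\fl,\overline\fl\}$. Suppose that $[\Gamma,\Gamma]$ does not surject onto it. By Goursat's lemma, two of the projective representations of $[\Gamma,\Gamma]$ then differ by an isomorphism of fields and possibly by duality. By Schur's lemma, the same holds for $\Gamma$. Evaluating at $g_0$, we see that the isomorphism sends $\zeta$ to $\zeta^{\pm1}$. Hence the two ideals are equal or conjugate, a contradiction.

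Finally, $\Gamma$ contains $(1+X)^{\ell^a}=1+\ell^aX$ for every $a\geq1$. The conjugates of $X$ modulo $\ell$ span the Lie algebra of $\SU(T/\ell T)$ over $\F_\ell$. Hence $\Gamma\cap\SU(T)$ surjects onto each layer of the congruence filtration of $\SU(T)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{connected}]
This is a hermitian version of \cite[Lemma 8.9]{EVW}; see also \cite{Kim}. We identify $(\bigwedge^2N)^\zeta$ with the group of hermitian tensors in $N\otimes_\O\overline N$. Fix a presentation $N=(\O/e\O)^t/L$. For large $m$, a surjection $v\colon T\to N$ lifts to a surjection onto $(\O/e\O)^t$. The lift is a basis $(v_1,\dots,v_t)$ of a direct summand of $T^\vee$, and its Gram matrix lifts $\omega(v)$. Every hermitian matrix occurs in this way, so every $\omega$ occurs.

For large $m$, there are vectors $w_1,\dots,w_t$ which are dual to the $v_i$ and span a totally isotropic submodule. If $\omega(v)=\omega(v')$, the two Gram matrices differ by $A+A^*$, where the columns of $A$ lie in $L$. Replacing $(v_i)$ by $(v_i)-A(w_i)$ does not change $v$, and it makes the Gram matrices equal. Then $(v_i,w_i)$ and $(v'_i,w'_i)$ are bases of unimodular submodules with the same Gram matrix. By Witt's theorem, an isometry carries one to the other. Adjusting its determinant on the orthogonal complement, we may take it in $\SU(T)\subset\Gamma$.
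\end{proof}

\section{Proof of Theorem \ref{main} (part 2)}\label{part2}
For $g\in N$, let $\xi_g\in H_0(Y^0_{1_c})$ be the class of the trivial torsor with framing $g$. We put
$$u:=\sum_{g\in N}\xi_g.$$
In this section, we shall compare the operators $\xi_g$ by letting a small pole travel among the other poles.

\begin{prop}\label{nilpotent}
Let $r\neq0$, and let $Y$ be a connected component of $Y_r^0$ whose homomorphisms $T_f\to N$ have image $N'$. If $g-g'\in N'$, then $(\xi_g-\xi_{g'})^{s}$ annihilates $H_i(Y)$ for $s=(i+1)^2$.
\end{prop}
\begin{proof}
Let $\T\to Y$ be the total space of the universal torsor, which is a smooth relative curve. Let $F\to Y$ be the space of $s$-tuples of points of $\T$ with distinct images $a_1,\dots,a_s\in\A^1$. For a parameter $\lambda\neq0$, the function $f+\sum_j\lambda(x-a_j)^{-c}$ has type $r':=r+s1_c$.

Let $P\subset P_r\times\A^s$ be the open set where the $a_j$ are distinct and are not roots of $B$. At a point of the tube of $P\times\{0\}\subset P\times\A^1$, the torsor $\T$ is trivial on the open unit disc around $a_j$. The chosen point above $a_j$ extends to a section on this disc. Using these sections as the $t_j$, we glue in trivial torsors on the discs, as in the proof of Proposition \ref{glue}. By Lemma \ref{algebraize}, we obtain a morphism
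$$\gamma\colon F'\setminus\{\lambda=0\}\to Y^0_{r'},$$
where $F'$ is an \'etale neighborhood of $F\times\{0\}$ in $F\times\A^1$. Along $\lambda=0$, the direct image of $\Lambda$ from the complement is $\Lambda\oplus\Lambda[-1]$, split by the class of $\lambda$. Pulling back by $\gamma$ and taking the first component gives a map $\gamma^\sharp\colon H^i(Y^0_{r'})\to H^i(F)$.

Now fix distinct $a_1,\dots,a_s\in k^\times$. On the tube of the origin of $P_r$, the framing $\tau$ extends to $\{\lvert x\rvert\geq1\}$. Hence, on the pull-back $Y'$ of $Y$ to an \'etale neighborhood of the origin, we have sections $\sigma_j(h):=\tau(a_j)-h$ of $\T$ for $h\in N$. By \eqref{shift}, the restriction of $\gamma$ to $\sigma=(\sigma_j(h_j))_j$ is given by $\mu$, with trivial torsors framed by the $h_j$. Therefore,
\begin{equation}\label{compare}
\langle z,\xi_{h_1}\cdots\xi_{h_s}m\rangle=\langle\sigma^*\gamma^\sharp z,m\rangle\qquad(z\in H^i(Y^0_{r'}),\ m\in H_i(Y)).
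\end{equation}
Here $m$ is regarded as a functional on $H^i(Y')$ through the stalk at the origin.

From now on, we work over $Y'$. For $0\leq j\leq s$, let $\T_j$ be $\T$ with the points above $a_{j+1},\dots,a_s$ removed. Let $p_j\colon G_j\to Y'$ be its $j$-th fiber power, and let $\iota_j\colon F_j\to G_j$ be the open subset where the images in $\A^1$ are distinct. Thus $F_0=Y'$, and $F_s$ is the pull-back of $F$. Appending $\sigma_{j+1}(g)$ or $\sigma_{j+1}(g')$ gives two maps of pairs $(G_j,F_j)\to(G_{j+1},F_{j+1})$. Let $\delta_j$ be the difference of the two pull-backs. By \eqref{compare}, it suffices to show that $\delta_0\cdots\delta_{s-1}$ vanishes on $H^i(F_s)$.

Both maps act on the Leray spectral sequences (compare \cite{Tot})
$$R^ap_{j*}R^b\iota_{j*}\Lambda\Rightarrow R^{a+b}(p_j\iota_j)_*\Lambda.$$
We claim that $\delta_j$ vanishes on the initial terms. Both maps factor through the open subset $G_j\times_{Y'}\T_{j+1}$ of $G_{j+1}$. They land in the part where the last point has a different image from the others. On that part, $R^b\iota_{j+1*}\Lambda=\pr^*R^b\iota_{j*}\Lambda$ by smooth base change. By Lemma \ref{standard} (3), this equality extends to a morphism from the left side to the right side on all of $G_j\times_{Y'}\T_{j+1}$.

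It thus suffices to compare the two pull-backs on the cohomology of a sheaf of the form $\pr^*\cF$. They are induced by the two maps $\Lambda\to R\pi_!\pi^!\Lambda$ given by the sections, where $\pi\colon\T_{j+1}\to Y'$. Since $g-g'\in N'$, the two sections lie in the same component of every geometric fiber of $\pi$. Hence these two maps agree over every strict henselization of $Y'$, and the claim follows.

Consequently, a composite of $i+1$ consecutive $\delta_j$ vanishes on the sheaves $R^a(p_j\iota_j)_*\Lambda$ for $a\leq i$. By the Leray spectral sequence over $Y'$, a composite of $i+1$ such composites vanishes on $H^i$.
\end{proof}

\begin{lem}\label{finite}
There exists $j_0\geq1$ such that $H_0(Y^0_{j1_c})=uH_0(Y^0_{(j-1)1_c})$ for every $j\geq j_0$.
\end{lem}
\begin{proof}
We put $R:=\bigoplus_jH_0(Y^0_{j1_c})$. Let $z$ be a component of $Y^0_{j1_c}$ with image $N'$ and invariant $\omega\in\bigwedge^2N'$, where $j$ is large. We apply Proposition \ref{connected} to $N'$. There is a component $z'$ of type $(j-1)1_c$, consisting of framed $N'$-torsors, with the same image and invariant. Moreover, $\xi_0z'$ and $z$ lie over the same component of $V_{j1_c}$. Hence $z$ is an $N$-translate of $\xi_0z'$, and it is divisible by some $\xi_g$. It follows that $R$ is a finite module over $\Lambda[\xi_g\mid g\in N]$.

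The image attached to $\xi_g\xi_{g'}$ contains $g-g'$, by the last paragraph of Section \ref{gluing}. So Proposition \ref{nilpotent} gives $(\xi_g-\xi_{g'})\xi_g\xi_{g'}=0$. At a solution of these equations, all the non-zero coordinates are equal. Hence the only solution with $u=0$ is the origin, and $R/uR$ is finite-dimensional.
\end{proof}

\section{Proof of Theorem \ref{main} (part 3)}\label{part3}
In this section, we shall prove homological stability. We put $D:=j_0e\cdot\sharp N$.

\begin{prop}\label{stability}
Multiplication by $u$ is an isomorphism $H_i(Y_{r-1_c})\to H_i(Y_r)$ if $r_c>26Di+5D$.
\end{prop}

The geometric input is the following lemma.

\begin{lem}\label{artin}
We have $H_c^a(Z_r,\mathcal A_r)=0$ for $a<\lvert r\rvert$.
\end{lem}
\begin{proof}
Since $Y_r\to P_r$ is affine and quasi-finite, the direct image of $\Lambda[n(r)]$ is perverse. The subvariety $Z_r$ is cut out by $d(r)$ equations. Hence $\mathcal A_r$ lies in perverse degrees $\geq n(r)-d(r)=\lvert r\rvert$. Since $Z_r$ is affine, the assertion follows from Artin's vanishing theorem.
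\end{proof}

We first form the cone of $u$ at all points of the line at once. The multiplication maps $\add\colon Z_r\times Z_{r'}\to Z_{r+r'}$ are finite. Hence $\cF*\cF':=\add_*(\cF\boxtimes\cF')$ is an exact symmetric tensor product, and $H_c^*$ is multiplicative for it. Let $E$ be the constant sheaf on $Z_{1_c}=\A^1$. For $m\geq2$, its exterior power $\bigwedge^mE$ with respect to $*$ has zero stalk at the origin and has $H_c^*=0$.

On the coprime locus of $Z_r\times Z_{1_c}$, the isomorphism \eqref{factor} followed by contraction with $u$ gives a morphism
$$\add^*\cH^b_{r+1_c}\to\pr^*\cH_r^b.$$
It is independent of $\rho$ by Proposition \ref{glue} (3), because $u$ is $N$-invariant. By Lemma \ref{standard} (3), it extends uniquely to $Z_r\times Z_{1_c}$. We obtain $\partial\colon\cH^b_{r+1_c}\to\cH^b_r*E$. The twofold iterate of $\partial$ is symmetric in the two copies of $E$, and $\partial$ is compatible with \eqref{factor}. Indeed, by the uniqueness, both statements can be checked where the additional points are distinct from all the others, and there they follow from Proposition \ref{glue} (1).

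Hence we have a Koszul complex on $Z_r$,
$$\cK_r^b:=\bigl[\,\cH_r^b\to\cH^b_{r-1_c}*E\to\cH^b_{r-2\cdot1_c}*\textstyle\bigwedge^2E\to\cdots\bigr],$$
starting in degree $0$. Its cohomology fits into exact sequences
\begin{equation}\label{les}
H_c^{a-3}(\cH^b_{r-1_c})\to H_c^a(\cK_r^b)\to H_c^a(\cH_r^b)\to H_c^{a-2}(\cH^b_{r-1_c}).
\end{equation}
Let $\cG_r^{b,m}$ be the $m$-th cohomology sheaf of $\cK^b_r$. It is equivariant for translations and for $\Gm$. Let $G_r^{b,m}$ be its stalk at the origin, which is also its space of global sections. We call $(b,m)$ the \textit{degree}. We have $G_r^{b,m}=0$ for $m\geq2$. The spaces $G_r^{b,0}$ and $G_r^{b,1}$ are dual to the cokernel and the kernel of $u\colon H_b(Y_{r-1_c})\to H_b(Y_r)$. All these objects are further graded by $\nu\in N$.

Near a diagonal point, \eqref{factor} gives $\cK_r\cong\boxtimes_j\cK_{r^j}$, and hence
\begin{equation}\label{factorG}
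\cG_r\cong\cG_{r^1}\boxtimes\dots\boxtimes\cG_{r^s}.
\end{equation}
In particular, $\cG_r$ pulls back to a lisse sheaf with stalk $\bigotimes_jG_{r^j}$ on the space of $s$ distinct ordered points with multiplicities $r^1,\dots,r^s$. This lisse sheaf is graded by the degree and the value of $\nu$ of each factor. By Proposition \ref{glue} (2), the grading is independent of $\rho$.

A \textit{decomposition} of $r$ is a list of non-zero types with sum $r$, each equipped with a degree and a value of $\nu$. We say that it \textit{occurs} in $z\in G_r^{b,m}$ if the corresponding component of the section $z$ is non-zero. Since configuration spaces are connected, this can be checked at any one point. We call $z\neq0$ \textit{primitive} if no decomposition with two or more parts occurs in it, that is, if $z$ is supported on the line $\Delta\subset Z_r$ where all the roots coincide.

\begin{lem}\label{merge}
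Let $z\in G_r^{b,m}$.
\begin{enumerate}
\item If a decomposition occurs in $z$, so does every decomposition obtained from it by merging parts.
\item If a decomposition occurs in $z$ and has the largest possible number of parts, then for each part there is a primitive element of the same type and degree.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose that a component of $z$ with respect to \eqref{factorG} vanishes at a diagonal point. Then it vanishes on a neighborhood, which meets every finer configuration space. By associativity, all the components refining it vanish there.

(2) Write the component as $\sum z_\beta\boxtimes z'_\beta$, where the $z_\beta\neq0$ belong to the given part and the $z'_\beta$ are linearly independent. The support of $z_\beta$ is closed and $\Gm$-stable. If $z_\beta$ is not primitive, its support has points outside $\Delta$ in every neighborhood of the origin. Then \eqref{factorG} shows that a decomposition with more parts occurs.
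\end{proof}

Proposition \ref{stability} is a consequence of the next lemma. We put $\phi(b,m):=26Db+5Dm$.

\begin{lem}\label{bound}
Assume $G_r^{b,m}\neq0$. Then $r_c\leq D$ if $(b,m)=(0,0)$, and $r_c\leq\phi(b,m)$ otherwise.
\end{lem}
\begin{proof}
A non-zero $z\in G_r^{0,0}$ is a locally constant function on $Y_r$. Every component of $Y_r$ surjects onto $U_r$, so some decomposition into single poles occurs in $z$. If $r_c>D$, there are $j_0e$ parts of type $1_c$ with the same value of $\nu$. Merging them, we obtain a part of type $j_0e1_c$ with $\nu=0$. This contradicts Lemma \ref{finite}.

Now let $(b,m)\neq(0,0)$ with $m\leq1$, and assume the lemma for lexicographically smaller degrees. We proceed in four steps. The first three apply to an arbitrary type $r$.

First, let $b'<b$, or let $(b',m')=(b,0)$ and $m=1$. Suppose $H^a_c(\cG_r^{b',m'})\neq0$. Stratify $Z_r$ by the multiplicities of the roots. Then $H_c^a$ is non-zero on some space of $s$ distinct ordered points. This space is smooth and affine of dimension $s$, and the sheaf is lisse on it, so $s\leq a$. Applying the induction hypothesis to each factor of a non-zero stalk, we get
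\begin{equation}\label{stepA}
H_c^a(\cG_r^{b',m'})\neq0\ \Longrightarrow\ r_c\leq\phi(b',m')+Da.
\end{equation}
Hence, for $b'<b$, the non-vanishing of $H_c^a(\cK_r^{b'})$ implies $r_c\leq\phi(b',a)$. By \eqref{les} and induction on $a$, we get
\begin{equation}\label{stepB}
H_c^a(\cH_r^{b'})\neq0\ \Longrightarrow\ r_c\leq\phi(b',a)\qquad(b'<b).
\end{equation}

Second, we consider the spectral sequence $H_c^a(\cH_r^b)\Rightarrow H_c^{a+b}(\mathcal A_r)$. Suppose $H_c^a(\cH_r^b)\neq0$ with $a\in\{2,3\}$. By Lemma \ref{standard} (2), this term receives no differentials. If it survives, Lemma \ref{artin} gives $r_c\leq b+3$. Otherwise, $H_c^{a+s}(\cH_r^{b-s+1})\neq0$ for some $s\geq2$, and \eqref{stepB} gives $r_c\leq\phi(b-1,5)=26Db-D$. Hence
\begin{equation}\label{stepC}
H_c^2(\cH_r^b)\neq0\text{ or }H_c^3(\cH_r^b)\neq0\ \Longrightarrow\ r_c\leq\max\{3,\,26Db-D\}.
\end{equation}

Third, we show that
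\begin{equation}\label{stepD}
G_r^{b,m}\text{ contains a primitive element}\ \Longrightarrow\ r_c\leq\phi(b,m)-D.
\end{equation}
A primitive element generates a subsheaf $\Lambda_\Delta\subset\cG_r^{b,m}$. The quotient has $H_c^1=0$ by Lemma \ref{standard} (2), so $H_c^2(\cG_r^{b,m})\neq0$. This term receives no differentials in the spectral sequence converging to $H_c^*(\cK_r^b)$.
\begin{itemize}
\item If $m=0$, then $b\geq1$ and $H_c^2(\cK_r^b)\neq0$. We conclude by \eqref{les} and \eqref{stepC}.
\item If $m=1$ and $H_c^4(\cG_r^{b,0})\neq0$, then \eqref{stepA} gives $r_c\leq26Db+4D$, as required.
\item If $m=1$ and $H_c^4(\cG_r^{b,0})=0$, then $H_c^3(\cK_r^b)\neq0$. By \eqref{les} and Lemma \ref{standard} (2), either $r=1_c$ or $H_c^3(\cH_r^b)\neq0$. We conclude by \eqref{stepC}.
\end{itemize}

Fourth, let $z\in G_r^{b,m}$ be non-zero, and take a decomposition occurring in $z$ with the largest number of parts. Suppose that at least two parts have non-zero degree. We merge the decomposition into two parts of non-zero degree. Both degrees are smaller than $(b,m)$ and $\phi$ is additive, so $r_c\leq\phi(b,m)$. Suppose instead that only one part has non-zero degree. It contributes at most $\phi(b,m)-D$ to $r_c$, by Lemma \ref{merge} (2) and \eqref{stepD}. The other parts merge into one part of degree $(0,0)$, which contributes at most $D$.
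\end{proof}

\section{Proof of Theorem \ref{main} (part 4)}\label{part4}
In this section, we shall prove Theorem \ref{coh}. For $r\neq0$, we identify $H_*(V_r)$ with $H_*(Y_r^0)^N$ by transfer. Thus $H(N):=\bigoplus_{r\neq0}H_*(V_r)$ is an algebra without unit. Let $\varepsilon\colon H_*(V_r)\to H_*(U_r)$ be the push-forward.

We put $N^\vee:=\Hom(N,\Z/e\Z)$, with the contragredient action of $\zeta$, and write $V^\vee(f)$ for the group attached to $N^\vee$. The cup product $V(f)\times V^\vee(f)\to\Z/e\Z$ is perfect. The space $H_*(V_r)$ is the homology of $U_r$ with coefficients in the local system of functions on $V(f)$. Hence, after we embed $\Z/e\Z$ in $\Lambda^\times$, the finite Fourier transform gives a linear isomorphism
$$\Phi\colon H(N)\to H(N^\vee).$$
The component of $\Phi(m)$ on the zero section is $\varepsilon(m)$.

\begin{lem}\label{fourier}
We have $\Phi(mm')=\sharp N\cdot\Phi(m)\Phi(m')$.
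\end{lem}
\begin{proof}
We check this on local systems near a diagonal point, with $f=f_1+f_2$. We put $L:=\mu(Y^0(f_1)\times Y^0(f_2))/N$. This is a subgroup of index $\sharp N$ in $V(f)$. It surjects onto $V(f_1)\times V(f_2)$, with kernel $L_0$ of order $\sharp N$. The product of two functions is obtained by pulling back their tensor product to $L$ and extending by zero.

Let $L'\subset V^\vee(f)$ be the corresponding subgroup for $N^\vee$. By Proposition \ref{glue} (4), the pairing on $L\times L'$ is the sum of the pairings for $f_1$ and $f_2$. So $L'$ annihilates $L_0$, and it is the whole annihilator because it has index $\sharp N$. The Fourier transform of the product therefore vanishes outside $L'$. On $L'$, it is $\sharp L_0$ times the product of the Fourier transforms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coh}]
Let $m\in H_i(V_{r,\omega})$ satisfy $\varepsilon(m)=0$. We shall show that a power of $u$ annihilates $m$.

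The class $\Phi(m)$ is supported on non-zero homomorphisms $T_f\to N^\vee$. Let $\xi_g^\vee$ $(g\in N^\vee)$ be the classes of Section \ref{part2} for $N^\vee$. We put
$$a^\vee:=\sum_{g\in N^\vee}\ \prod_{h\neq g}(\xi^\vee_g-\xi^\vee_h)^{(i+1)^2}.$$
This element is invariant under $N^\vee$. By Proposition \ref{nilpotent}, each summand annihilates $\Phi(m)$. The monomials supported on the zero section are exactly the pure powers of the $\xi^\vee_g$. Since $\sharp N\geq3$, each of them has coefficient $1$ in $a^\vee$. Hence $a:=\Phi^{-1}(a^\vee)$ satisfies $\varepsilon(a)\neq0$, and $am=0$ by Lemma \ref{fourier}.

We multiply $a$ by the class of a component consisting of surjections. This preserves both properties. By Proposition \ref{connected}, we may thus assume that $a$ is a non-zero linear combination of the classes $z_\eta$ of the connected schemes $V_{j1_c,\eta}$, where $j$ is large and divisible by $\sharp N$. The class $z_\eta m$ has invariant $\omega+\eta$. So these classes have disjoint supports, and $z_\eta m=0$ for some $\eta$.

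We put $t:=\prod_{g\in N}\xi_g$. Both $t^{2j/\sharp N}$ and $z_\eta z_{-\eta}$ are non-zero elements of the one-dimensional space $H_0(V_{2j1_c,0})$. Hence a power of $t$ annihilates $m$. By Proposition \ref{nilpotent}, so does a power of each $\xi_g-\xi_0$. Therefore every $\xi_g$ is nilpotent modulo the annihilator of $m$, and so is $u$.

By Proposition \ref{stability}, we get $m=0$ if $r_c\geq26D(i+1)$. Thus $\varepsilon$ is injective on $H_i(V_{r,\omega})$ in this range. For large $r_c$, the scheme $V_{r,\omega}$ is non-empty, as we see by multiplying a component of $V_{r_c1_c,\omega}$ by a trivial torsor. Then $\varepsilon$ is also surjective, by transfer. There are only finitely many $c<p$, so one constant $\alpha$ works for all of them.
\end{proof}

\section{Proof of Theorem \ref{main} (part 5)}\label{part5}
In this section, we shall bound the cohomology outside the stable range and count points. As in \cite{Katz01}, we bound Betti numbers by Euler characteristics of general sections.

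\begin{lem}\label{betti}
We have $\dim H^i(V_r)\leq4(60\cdot\sharp N)^{n(r)}$ for every $i$ and every $r\neq0$.
\end{lem}
\begin{proof}
We put $n:=n(r)$ and $d:=d(r)$, and we may assume $i\leq n$. Let $S$ be the ring obtained from the Witt vectors of $k$ by adjoining a primitive $p$-th root of unity $1+\varpi$. Over $S$, we put $A:=B+\varpi^pC$.

Consider any lift of a point of $U_r(k)$. Near a root of $B_c$, the polynomial $A$ has $c$ roots at mutual distance $\lvert\varpi\rvert^{p/c}$, because $c$ is prime to $p$. Hence the discriminant of $A$, divided by a suitable power of $\varpi$, reduces to a unit on $U_r$. Let $\widetilde U\subset\A^n_S$ be the affine open subset where this function, the discriminant of $\prod B_c$ and the resultant of $B$ and $C$ are invertible. Its special fiber is $U_r$. Its generic fiber is the space of tuples $((B_c),A)$ of monic polynomials with separable product.

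The equation $((1+\varpi y)^p-1)/\varpi^p=C/B$ defines a $\Z/p\Z$-torsor lifting \eqref{AS} outside the divisor $A\prod B_c=0$; see \cite{SOS}. The sum of $1+\mathrm{Swan}$ over the points of this divisor equals $n$ in every fiber. By Deligne's theorem \cite{Lau}, this constancy implies that the groups $H_c^1$ of the twists of $N$ form a locally constant sheaf. Hence $V_r$ lifts to a finite \'etale covering $\widetilde V\to\widetilde U$ of degree $(\sharp N)^{n-2}$.

Consider the polynomials over $S[1/p]$ of degree $\leq c$ in the coefficients of each $B_c$ and of degree $\leq1$ in those of $A$. They include the coefficients of $B_c$ and of $C$. Among them, we choose $g_1,\dots,g_{n+1}$ which are integral on $\A^n_S$ and general in both fibers. Let $\widetilde V^s\subset\widetilde V$ be the smooth affine $S$-scheme $g_1=\dots=g_s=0$. Let $\chi_s$ be the Euler characteristic of the geometric generic fiber of the corresponding subscheme of $\widetilde U$. For $s=n-i$, we claim that
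\begin{equation}\label{chain}
\dim H^i(V_r)\leq\dim H^i(\widetilde V^s_k)\leq\dim H^i(\widetilde V^s_{\overline\eta})\leq(\sharp N)^n(\lvert\chi_s\rvert+\lvert\chi_{s+1}\rvert).
\end{equation}
By the affine weak Lefschetz theorem \cite[Section 3.4]{Katz93}, the cohomology of a smooth affine variety relative to a general hyperplane section, for a quasi-finite map to an affine space, is concentrated in the middle degree. This gives the first inequality. It also gives the last, because Euler characteristics are multiplicative in \'etale coverings in characteristic zero.

By Gabber's affine vanishing theorem over a discrete valuation ring \cite{Ill}, we have $H^{i+2}(\widetilde V^s)=0$. By the Gysin sequence, $H^i(\widetilde V^s_k)$ is then a quotient of $H^{i+1}(\widetilde V^s_\eta)=H^1(\eta,H^i(\widetilde V^s_{\overline\eta}))$. This gives the middle inequality.

It remains to bound $\chi_s$. Ordering the roots gives an \'etale covering of $\widetilde U_{\overline\eta}$, of degree $d!\prod r_c!$, by the complement of the diagonals in $\A^n$. The $g_j$ are general members of a base point free linear system on $(\P^1)^n$, whose partial degrees have sum $2d\leq2n$. Let $\A^t\subset(\P^1)^t$ be a partial diagonal. Let $h_1,\dots,h_t$ be the point classes of the factors, and let $H$ be the class of the system. By Bertini's theorem, the locus $g_1=\dots=g_s=0$ in $\A^t$ has Euler characteristic
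$$\deg\Bigl(\frac{H^s}{(1+H)^s}\prod_{a=1}^t(1+h_a)\Bigr).$$
Its absolute value is at most $\sum_{j\leq t}2^j(2n)^j\leq2(4n)^t$.

The absolute values of the M\"obius function of the partition lattice, weighted by $x^t$, have sum $x(x+1)\cdots(x+n-1)$. Hence inclusion-exclusion gives
$$\lvert\chi_s\rvert\leq\frac{2(5n)^n}{d!\prod r_c!}\leq2\cdot15^n\frac{n!}{d!\prod r_c!}\leq2\cdot60^n.$$
Here the multinomial coefficient is at most $2^d\prod2^{(c+1)r_c}\leq4^n$, because $\frac12+\sum_c2^{-c-1}\leq1$. The lemma follows from \eqref{chain}.
\end{proof}

We now finish the proof. Below, $M_1,M_2$ are constants depending only on $p$ and $N$.

The scheme $V_r$ is defined over $\F_q$. For $f\in U_r(\F_q)$, the coinvariants of Frobenius on $T_f$ are $\Cl_\ell(X_f)$. Hence the rational points of $\coprod_\omega V_{r,\omega}$ above $f$ are the surjections $\Cl_\ell(X_f)\to N$. Frobenius multiplies the Weil pairing by $q$, so it preserves exactly $w_q(N)$ of the indices $\omega$, and the other $V_{r,\omega}$ contribute no rational points.

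We put $m(r):=\max_{c<p}r_c$. The weights of $H^i$ of a smooth variety are at least $i$. By the trace formula, Poincar\'e duality, Theorem \ref{coh} and Lemma \ref{betti}, each preserved index satisfies
\begin{equation}\label{count}
\lvert\sharp V_{r,\omega}(\F_q)-\sharp U_r(\F_q)\rvert\leq M_1^{n}q^{n+1-m(r)/(2\alpha)},\qquad n=n(r).
\end{equation}

We put $\kappa(r):=\sum\lfloor c/p\rfloor r_c$. Two functions in $U_r(\F_q)$ define the same covering if and only if they differ by $g^p-g$, where $g(\infty)=0$ and $g$ has poles of order $\leq\lfloor c/p\rfloor$ at the roots of $B_c$ and no others. So each covering of type $r$ is represented exactly $q^{\kappa(r)}$ times. Since
$$n(r)\leq p^2m(r)+2p\,\kappa(r),$$
there exists $\delta>0$ such that $\kappa(r)+m(r)/(2\alpha)\geq\delta n(r)$ for every $r$. There are at most $2^n$ types with $n(r)=n$. Dividing \eqref{count} by $q^{\kappa(r)}$ and summing, we obtain
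$$\Big\lvert\sum_{X\in \mathrm{AS}_n(q)}\sharp\Sur_\O(\Cl_\ell(X),N)-w_q(N)\,\sharp \mathrm{AS}_n(q)\Big\rvert\leq M_2^nq^{n+1-\delta n}.$$

Finally, consider the type with $n=2r_1+3r_2$ and $r_2\in\{0,1\}$. It has $\kappa(r)=0$. There are $q^{r_2}$ choices of $B_2$, at least $q^{r_1}/3$ choices of $B_1$, and at least $(q-1)^{d(r)}$ choices of $C$. Hence $\sharp \mathrm{AS}_n(q)\geq3^{-n}q^n$, and the required estimate holds with $M=3M_2$. For even $n$, this type is the one with only simple poles, so the same argument applies to the ordinary subfamily. The proof of Theorem \ref{main} is complete.

\end{document}
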